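# The unitary dual of a Lie supergroup generated by its odd part

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the irreducible unitary representations, ordinary and projective, of every simply connected real Lie supergroup whose Lie superalgebra is generated by its odd part. No simplicity, reductivity or nilpotency is assumed. The projective unitary dual is a product of explicit sets, one for each chief factor. The main step for the simple factors is a positivity principle: for basic Lie superalgebras other than $\mathfrak{osp}(1|2n)$, the evident necessary condition $[Q,Q^*]\ge0$ on the weights already implies unitarity.

## 1. Introduction and results

Fioresi and Gavarini [FG] study real forms of Lie superalgebras and supergroups, and call a real form super-compact if it embeds in a unitary superalgebra. Behind this lies a basic question: what are the unitary representations of a given real form?

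Throughout, $\mathfrak g$ is a finite-dimensional complex Lie superalgebra with a *star*: an antilinear, parity-preserving involution with $[x,y]^*=[y^*,x^*]$. Stars correspond to the standard real structures $\phi$ of [FG], by $x^*=-\phi(x)$ for even $x$ and $x^*=-i\phi(x)$ for odd $x$. We do not consider graded real structures. An element is *Hermitian* if $x^*=x$.

Call $\mathfrak g$ *oddly generated* if $\mathfrak g_{\bar0}=[\mathfrak g_{\bar1},\mathfrak g_{\bar1}]$. Every Lie superalgebra is an extension of an ordinary Lie algebra by an oddly generated ideal, and the unrestricted question contains the unitary dual problem for all Lie groups. We answer it for all oddly generated $\mathfrak g$.

### Previous results

Unitary representations of Lie supergroups were defined in [CCTV], where super Poincaré groups were treated. Salmasian [Sa] treated nilpotent supergroups. Neeb and Salmasian [NS] proved that the irreducible unitary representations of an oddly generated supergroup are highest weight modules, without determining which weights occur. Related structural results are in [AN, NY].

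For basic Lie superalgebras, finite-dimensional unitary modules were classified by Gould and Zhang [GZ], and modules with integral weights were treated by Furutsu and Nishiyama [FN]. Jakobsen [J] proposed a full classification, but Günaydin and Volin [GV] found errors in it already in type A. Type A is settled in [GV, Sch, GPRZ]; [Sch] leaves the other types to future work. Lists for the superconformal algebras appear in [DP, Mi, OY]. The list for $\mathfrak{osp}(1|2n)$ is due to Dobrev, Zhang and Salom, with a sketch in general and proofs in low rank [DZS].

### The general theorem

Let $\operatorname{Irr}(\mathfrak g)$ be the set of irreducible projective unitary representations of the simply connected real supergroup, up to equivalence and parity reversal. The ordinary representations are those whose class in $H^2(\mathfrak g)$ vanishes. As for Clifford modules, the tensor products below may split into copies of one simple module, up to parity. We write $\boxtimes$ for that simple module.

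**Theorem A.** *Let $\mathfrak g$ be oddly generated. Choose a maximal chain of $*$-ideals $0=\mathfrak g^0\subset\dots\subset\mathfrak g^s=\mathfrak g$, and put $\mathfrak a_i=\mathfrak g^i/\mathfrak g^{i-1}$. Then*
$$X_1\times\dots\times X_s\longrightarrow\operatorname{Irr}(\mathfrak g),\qquad (N_1,\dots,N_s)\longmapsto N_1\boxtimes\dots\boxtimes N_s$$
*is a bijection. Here $X_i$ is a set of representations of $\mathfrak g/\mathfrak g^{i-1}$ that remain irreducible on $\mathfrak a_i$. It consists of the trivial representation and the following.*

1. *If $\mathfrak a_i$ is abelian: one oscillator representation for each pair $(\omega,\mathfrak c)$. Here $\omega$ is a nondegenerate, even, super skew-symmetric, $\mathfrak g$-invariant form on $\mathfrak a_i$ such that $\omega(x,y^*)$ is Hermitian, and positive definite on the odd part. The $*$-subalgebra $\mathfrak c$ is a complement to $\mathfrak a_i$ in $\mathfrak g/\mathfrak g^{i-1}$, taken up to conjugation by $e^{\operatorname{ad}y}$ with $y=-y^*\in(\mathfrak a_i)_{\bar0}$.*
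2. *If $\mathfrak a_i=\mathfrak k\otimes\Lambda(\xi)$, with $\mathfrak k$ a simple Lie algebra whose real form is compact: one Dirac representation for each $\kappa>0$ and each finite-dimensional simple $\mathfrak k$-module.*
3. *If $\mathfrak a_i$ is basic: the representations of Theorem B.*
4. *If $\mathfrak a_i=\mathfrak{psq}(n)$, $n\ge3$: the representations of Theorem C. If $\mathfrak g$ induces an outer derivation of $\mathfrak a_i$, omit those with $\lambda_n<0$ and $\sum\lambda_j^{-1}=0$.*
5. *In every other case: nothing.*

The oscillator and Dirac representations are constructed in §4.

### Basic Lie superalgebras

"Basic" means simple, with nonzero odd part, reductive even part and a nondegenerate even invariant form. For $\mathfrak{psl}(n|n)$ we work in $\mathfrak{gl}(n|n)$.

Each entry of the list below specifies an invariant form and a grading $\mathfrak g=\bigoplus_{|j|\le2}\mathfrak g_j$, through the set $P$ of roots of $\mathfrak g_1$. Let $h_\alpha$ be dual to $\alpha$ under the form. The star is the one for which $\mathfrak k=\mathfrak g_0$ is compact and $[x_\alpha,x_\alpha^*]=h_\alpha$ for suitable root vectors $x_\alpha$, $\alpha\in P$.

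For a real $\mathfrak k$-dominant integral weight $\lambda$, let $L(\lambda)$ be the simple module generated by a $\mathfrak k$-module of highest weight $\lambda$ that is killed by $\mathfrak g_1$.

For real $x=(x_1\ge\dots\ge x_n)$ with integer differences, put $r(x)=\#\{i:x_i>x_n\}$, and write
$$x\in\mathcal W\iff x_n\in\{r(x),r(x)+1,\dots,n-1\}\cup(n-1,\infty).$$
The empty sequence lies in $\mathcal W$, and $x+t$ means $(x_i+t)_i$.

The coordinates below are orthogonal, with $(\varepsilon,\varepsilon)=1$ and $(\delta,\delta)=-1$ unless otherwise stated. The sequences $a,c$ are decreasing with integer differences, and $b$ is dominant in the standard order. In entries 2–7, $\lambda=-\sum a_i\delta_i+\sum b_j\varepsilon_j$.

1. **$\mathfrak{su}(p,q|N)$.** Here $P=\{\delta_i-\varepsilon_j,\ \varepsilon_j-\delta'_l\}$ and $\lambda=-\sum_1^p a_i\delta_i+\sum_1^N b_j\varepsilon_j+\sum_1^q c_l\delta'_l$, modulo the supertrace. Condition: $a-b_1\in\mathcal W$ and $c+b_N\in\mathcal W$.

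2. **$\mathfrak{osp}(N|2n,\mathbb R)$, $N\ge3$.** Here $P=\{\delta_i\pm\varepsilon_j\}$, together with the $\delta_i$ if $N$ is odd. Condition: $a-b_1\in\mathcal W$.

3. **$\mathfrak{osp}(2|2n,\mathbb R)$.** Here $P=\{\delta_i\pm\varepsilon_1\}$. Condition: $a-b_1\in\mathcal W$ and $a+b_1\in\mathcal W$.

4. **$\mathfrak{osp}(2n^*|2N)$, $n,N\ge1$.** Here $P=\{\delta_i\pm\varepsilon_j\}$. Condition: $a-b_1\in\mathcal W$.

5. **$\mathfrak{osp}(1|2n,\mathbb R)$.** Here $P=\{\delta_i\}$. Condition: $a+a_n-r(a)\in\mathcal W$.

6. **$D(2,1;\alpha)$, with even part $\mathfrak{sl}_2(\mathbb R)\oplus\mathfrak{su}_2\oplus\mathfrak{su}_2$.** Here $P=\{\delta\pm\varepsilon_1\pm\varepsilon_2\}$, $(\varepsilon_i,\varepsilon_i)=s_i$ with $s_1\ge s_2$, and $(\delta,\delta)=-s_1-s_2<0$. Put $y=(s_1+s_2)a-s_1b_1$. Condition for $s_2>0$: $y\ge s_2b_2$. Condition for $s_2<0$: $y\ge|s_2|(b_2+2)$, or $y=b_2=0$.

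7. **$F(4)$, with even part $\mathfrak{sl}_2(\mathbb R)\oplus\mathfrak{so}_7$.** Here $P=\{\delta+\frac12(\pm\varepsilon_1\pm\varepsilon_2\pm\varepsilon_3)\}$ and $(\delta,\delta)=-\frac34$. Condition: $3a\ge2(b_1+b_2+b_3)$.

8. **$F(4)$, with even part $\mathfrak{so}(2,5)\oplus\mathfrak{su}_2$.** Here $P=\{\frac12(\delta_0\pm\delta_1\pm\delta_2)\pm\varepsilon\}$, $(\varepsilon,\varepsilon)=\frac34$, and $\lambda=-a\delta_0+h_1\delta_1+h_2\delta_2+b\varepsilon$ with $h_1\ge h_2\ge0$. Put $y=a-\frac32b$. Condition: $y\ge h_1+h_2+4$; or $h_2=0$ and $y=h_1+3$; or $h_1=h_2=y=0$.

9. **$G(3)$, with even part $\mathfrak{sl}_2(\mathbb R)\oplus G_2$.** Here $P$ consists of $\delta$ and the isotropic roots $\delta+\beta$, with $\beta$ a short root of $G_2$, and $\lambda=-a\delta+b$. Condition: $2a\ge\langle b,\theta^\vee\rangle$, where $\theta$ is the highest short root.

**Theorem B.**

(a) *If a basic Lie superalgebra with star has a nontrivial irreducible projective unitary representation, then it is in the list, and $\operatorname{Irr}$ consists of the unitary $L(\lambda)$. For $\mathfrak{psl}(2|2)$ with nonzero central charge, the $\mathbb Z$-grading that defines $\mathfrak{gl}(2|2)$ is a further parameter; it can be any one whose two odd parts are exchanged by the star.*

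(b) *Outside entry 5, $L(\lambda)$ is unitary if and only if*
$$(\mu,\alpha)\ge0\quad\text{for all weights }\mu\text{ of }L(\lambda)\text{ and all }\alpha\in P.\tag{BPS}$$

(c) *In every entry, $L(\lambda)$ is unitary if and only if the stated condition holds.*

### The queer series

Let $\mathfrak{sq}(n)\subset\mathfrak q(n)$ be the subalgebra with even part $\mathfrak{gl}_n$ and odd part $\mathfrak{sl}_n$. It is a central extension of $\mathfrak{psq}(n)$.

**Theorem C.** *For $n\ge3$, $\operatorname{Irr}(\mathfrak{psq}(n))$ is trivial unless the even real form is $\mathfrak{su}_n$. In that case, with the star normalized as in §7, it consists of the simple $\mathfrak{sq}(n)$-modules with highest weight $\lambda\in\mathbb R^n$ such that:*

- *$\lambda_i-\lambda_{i+1}\in\mathbb Z_{\ge0}$, and $\lambda_i=\lambda_{i+1}$ only if both vanish;*
- *either $\lambda_n\ge0$, or $\lambda_{n-1}>0>\lambda_n$ and $\sum_i\lambda_i^{-1}\le0$.*

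The last alternative is a complementary series whose endpoints can be irrational. One endpoint is $(1,0,-1)+1/\sqrt3$.

**What is new.** To our knowledge Theorems A and C are new, as is Theorem B(b) outside type A. Several entries of the list overlap with the work cited above. Here they all receive one proof, independent of those lists and of the classification [EHW] for Lie groups.

## 2. Energy

In §§2–4, $\mathfrak g$ is oddly generated. A *unitary module* is a graded pre-Hilbert space $M$, with $M_{\bar0}\perp M_{\bar1}$, and an even linear map $\pi:\mathfrak g\to\operatorname{End}M$ such that
$$\pi(x^*)=\pi(x)^*,\qquad[\pi x,\pi y]=\pi[x,y]+\omega(x,y),\qquad\omega(x,y)\in\mathbb C.$$
Adding scalars to the even operators is an equivalence. For $\mathfrak a\subset\mathfrak g$, put $\hat{\mathfrak a}=\pi(\mathfrak a)+\mathbb C1$. Simple modules have countable dimension, so Schur's lemma applies: the supercommutant is $\mathbb C$, or $\mathbb C[J]$ with $J$ odd and $J^2=1$.

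An *energy* is an element $E=\frac12\sum[Q_i,Q_i]$, where the $Q_i$ are Hermitian and span $\mathfrak g_{\bar1}$. The energies form an open cone in the Hermitian part of $\mathfrak g_{\bar0}$.

Fix an energy $E$ that is *regular*, meaning that the multiplicity of the eigenvalue $0$ of $\operatorname{ad}E$ on $\mathfrak g$ is as small as possible. This multiplicity is additive over subquotients, so $E$ remains regular in quotients and central extensions. In a module we normalize $E=\sum\pi(Q_i)^2\ge0$.

The next lemma adapts the invariant cone arguments of [Ne, NS].

**Lemma 1.** *Let $M$ be a unitary module.*

(a) *The centralizer $\mathfrak t$ of $E$ in $\hat{\mathfrak g}_{\bar0}$ is an abelian Cartan subalgebra. Its Hermitian elements act diagonalizably on $\hat{\mathfrak g}$ with real eigenvalues, and no nonzero root vanishes on $E$.*

(b) *Suppose $M$ is simple. A $*$-stable abelian ideal of $\hat{\mathfrak g}_{\bar0}$ whose elements are ad-nilpotent on $\hat{\mathfrak g}$ consists of scalars.*

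(c) *Suppose $M$ is simple and $E$ is diagonalizable on $M$. Then $M$ is a $\mathfrak t$-weight module, and each bounded range of eigenvalues of $E$ spans a finite-dimensional space.*

*Proof.* (a) Choose a finite sum $f(x)=\sum\langle xv_j,v_j\rangle$ such that $f(Q^2)>0$ for every nonzero Hermitian odd $Q\in\hat{\mathfrak g}$. Let $\varphi$ be a $*$-automorphism of $\hat{\mathfrak g}$ fixing $1$ and $E$. Then $\sum f((\varphi\pi Q_i)^2)=f(E)$. So the group of such automorphisms is bounded on the odd part, and hence on $\hat{\mathfrak g}$.

For Hermitian $x\in\mathfrak t$, this group contains $e^{is\operatorname{ad}x}$ for all real $s$. Thus $\operatorname{ad}x$ is diagonalizable with real eigenvalues. The remaining claims follow from regularity of $E$.

(b) Let $x$ be a Hermitian element of the ideal. For all real $s$, the operator $e^{is\operatorname{ad}x}E=E+is[x,E]$ is a sum of squares of Hermitian operators. Hence $[x,E]=0$. By (a), $\operatorname{ad}x$ is diagonalizable as well as nilpotent. So $x$ is central, and therefore scalar.

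(c) Each root vector with $\alpha(E)<0$ lowers the energy by at least a fixed amount. Since $E\ge0$, some eigenvector is killed by all of them. By PBW its eigenspace is the lowest one, and it is simple over the centralizer of $E$. The subalgebra $\mathfrak t$ is central there, so it acts by scalars and the eigenspace is finite-dimensional. PBW gives the rest. ∎

**Proposition 2.** *Taking $E$-finite vectors identifies $\operatorname{Irr}(\mathfrak g)$ with the classes of simple unitary modules on which $E$ is diagonalizable.*

*Proof.* We use the following theorem [NS, §7]. Suppose an oddly generated superalgebra acts faithfully in an irreducible unitary representation of its supergroup. Let $\mathfrak t$ be the Cartan subalgebra of a regular energy on which no nonzero root vanishes. Then the $\mathfrak t$-finite smooth vectors form a dense simple weight module, which determines the representation. By Lemma 1(a), this applies to the superalgebra generated by the odd operators of any element of $\operatorname{Irr}(\mathfrak g)$.

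Conversely, let $M$ be as in the statement. Odd operators satisfy $\|Qv\|^2\le C\langle Ev,v\rangle$, and even operators are quadratic in odd ones. So if $v$ has energy at most $e$, then $xv$ has energy at most $e+C$, and $\|xv\|\le C_x(1+e)\|v\|$.

All vectors are therefore analytic, and the even action integrates by Nelson's theorem [Nel]. By the same estimates, the smooth vectors are $\bigcap_k\operatorname{dom}E^k$ and the odd operators extend to them. A closed invariant subspace is spanned by eigenvectors of $E$, which lie in $M$. Hence the representation is irreducible. ∎

From now on we use this algebraic description of $\operatorname{Irr}(\mathfrak g)$.

## 3. Factorization along an ideal

For a $*$-ideal $\mathfrak a$, let $X(\mathfrak g,\mathfrak a)$ be the set of $N\in\operatorname{Irr}(\mathfrak g)$ that are simple over $\mathfrak a$ and satisfy $\operatorname{End}_{\mathfrak a}N=\operatorname{End}_{\mathfrak g}N$. Here morphisms of both parities are allowed. The next result follows the pattern of Clifford–Mackey theory and of metaplectic factorization [Ne].

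**Proposition 3.** *The map $(N,K)\mapsto N\boxtimes K$ is a bijection*
$$X(\mathfrak g,\mathfrak a)\times\operatorname{Irr}(\mathfrak g/\mathfrak a)\longrightarrow\operatorname{Irr}(\mathfrak g).$$

*Proof.* Given $(N,K)$, put $C=\operatorname{End}_{\mathfrak a}N$. Then $\operatorname{Hom}_{\mathfrak a}(N,K\otimes N)=K\otimes C$. By the density theorem, $\mathfrak g$-submodules of $K\otimes N$ correspond to submodules of $K\otimes C$ under $\mathfrak g/\mathfrak a$ and $C$. So $K\otimes N$ is simple, or is a sum of two simple modules differing by parity. This defines the map.

Now let $M\in\operatorname{Irr}(\mathfrak g)$.

*Step 1: $M$ is isotypic over $\mathfrak a$.* In the lowest eigenspace choose a simple module $N^0$ for the centralizer of $E$ in $\hat{\mathfrak a}$. Put $N=U(\hat{\mathfrak a})N^0$. This space is $E$-stable, with lowest eigenspace $N^0$.

Let $0\ne v\in N$ have top energy component $v'$. Since $\langle v',v'\rangle\ne0$, there is an energy-homogeneous $u\in U(\hat{\mathfrak a})$ with $0\ne uv'\in N^0$. It kills the lower components of $v$. Hence $N$ is simple over $\hat{\mathfrak a}$.

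Let $N'$ be an $E$-stable copy of $N$ up to parity, and let $x\in\hat{\mathfrak g}$ be a homogeneous eigenvector of $\operatorname{ad}E$. Then $N'+xN'$ is an $E$-stable $\hat{\mathfrak a}$-module. The orthogonal complement of $N'$ in it is a homomorphic image of $N'$. So the sum of all such copies is $\mathfrak g$-stable, and $M$ is an orthogonal direct sum of them.

*Step 2: $N$ extends uniquely.* Put $C=\operatorname{End}_{\mathfrak a}N$. If $C=\mathbb C[J]$, then $[E,J]$ is a multiple of $J$, and it vanishes because $J^2=1$. So $J$ has an adjoint, and we may take $J^*=J$.

For $x\in\mathfrak g$, let $\sigma(x)$ be the compression of $\pi(x)$ to $N$. It induces the derivation $\operatorname{ad}\pi(x)$ of $\hat{\mathfrak a}$, and $\sigma(x^*)=\sigma(x)^*$. After averaging with $(-1)^{|x|}J\sigma(x)J$, it also supercommutes with $C$.

An operator that supercommutes with both $\hat{\mathfrak a}$ and $C$ is a scalar. Hence $[\sigma x,\sigma y]-\sigma[x,y]$ is a scalar, and $\sigma(E)$ differs from $E|_N$ by a scalar. Thus $(N,\sigma)\in X(\mathfrak g,\mathfrak a)$. For the same reason, $\sigma$ is determined up to scalars by the derivations it induces.

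*Step 3: the multiplicity space.* Let $K'=\operatorname{Hom}_{\mathfrak a}(N,M)$, with action
$$x\cdot\varphi=\pi(x)\varphi-(-1)^{|x||\varphi|}\varphi\sigma(x).$$
Define $\langle\varphi,\psi\rangle$ as the scalar part of $\psi^*\varphi\in C$. This makes $K'$ a unitary $\mathfrak g/\mathfrak a$-module. The embeddings onto the summands of Step 1 are eigenvectors of $E$ and span $K'$.

Since $M=K'\otimes_CN$, the module $K'$ is simple under $\mathfrak g$ and $C$ together. It is therefore a sum of at most two simple $\mathfrak g$-modules. If $K$ is one of them, then $M=N\boxtimes K$.

Finally, in any factorization of $M$, the first factor is determined by Steps 1 and 2. The second is then the simple constituent of $\operatorname{Hom}_{\mathfrak a}(N,M)$. ∎

By induction, the map in Theorem A is a bijection with $X_i=X(\mathfrak g/\mathfrak g^{i-1},\mathfrak a_i)$. It remains to compute these sets.

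## 4. Minimal ideals

Let $\mathfrak a$ be a minimal $*$-ideal and let $N\in X(\mathfrak g,\mathfrak a)$ be nontrivial. The elements of $\mathfrak a$ that act by scalars form a $*$-ideal. So $\mathfrak a$ acts *faithfully*, meaning that no nonzero element acts by a scalar. Note also that a purely even ideal commutes with $\mathfrak g_{\bar1}$, and is therefore central.

### 4.1. Abelian ideals

The form $\omega|_{\mathfrak a}$ is $\mathfrak g$-invariant, and $\omega(y,y^*)>0$ for odd $y\ne0$. Its radical is a purely even $*$-ideal. The radical commutes with the odd operators, so it acts by scalars and is zero.

Hence $\mathfrak c=\{x:\omega(x,\mathfrak a)=0\}$ is a $*$-stable complement to $\mathfrak a$. It is a subalgebra, because it consists of the $x$ for which $\operatorname{ad}\pi(x)$ preserves $\pi(\mathfrak a)$. Changing $\pi$ by a scalar functional with restriction $\omega(y,\cdot)$ to $\mathfrak a$, where $y=-y^*$ is even, replaces $\mathfrak c$ by $e^{\operatorname{ad}y}\mathfrak c$. So $N$ determines a pair as in Theorem A(1).

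For such a pair, let $A$ be the Weyl–Clifford algebra of $(\mathfrak a,\omega)$. Map $\mathfrak g$ to $A$ by the identity on $\mathfrak a$ and by symmetrized quadratic elements on $\mathfrak c$, through $\mathfrak c\to\mathfrak{osp}(\mathfrak a,\omega)$. By the uniqueness in Step 2, $\mathfrak g$ acts on $N$ through this map, up to scalars.

The algebra $A$ has faithful unitary Fock modules, so Lemma 1(a) applies to the image of $\mathfrak g$ in $A$. The kernel of $\operatorname{ad}E$ on $\mathfrak a_{\bar0}$ is symplectic and lifts to the abelian algebra $\mathfrak t$. It is therefore zero. Thus the negative eigenvectors in $\hat{\mathfrak a}_{\bar0}$ span a Lagrangian, and they kill the lowest eigenspace of $N$. Up to parity, $A$ has only one simple module with such a vacuum. So the pair determines $N$.

Conversely, given a pair, choose eigenvectors $b_j\in\hat{\mathfrak a}_{\bar0}$ with $[b_j,b_k]=0$ and $[b_j,b_k^*]=\delta_{jk}$ which, with their adjoints and $1$, form a basis. The Fock module of the $b_j$ is a simple unitary $A$-module. On it, $E$ is a real combination of the $b_j^*b_j$ plus a Hermitian element of the Clifford algebra, so $E$ is diagonalizable. This is the *oscillator representation*, and Theorem A(1) follows.

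### 4.2. The possible nonabelian ideals

Let $\mathfrak b\subset\mathfrak a$ be a minimal ideal of $\mathfrak g$, so that $\mathfrak a=\mathfrak b+\mathfrak b^*$ and $\mathfrak b$ is perfect.

Suppose $\mathfrak b\ne\mathfrak b^*$. The two ideals commute, and by perfectness their operators supercommute. Then $[\pi y,(\pi y)^*]=0$ for odd $y\in\mathfrak b$. So $\mathfrak b$ is even and hence central, a contradiction. Thus $\mathfrak a=\mathfrak b$.

By Cheng's theorem [Ch], a nonabelian minimal ideal has the form $\mathfrak s\otimes\Lambda(n)$ with $\mathfrak s$ simple.

*The case $n\ge1$.* Let $\mathfrak r=\mathfrak s\otimes\Lambda^{\ge1}$ be the radical of $\mathfrak a$, and let $\mathfrak z=\mathfrak s\otimes\Lambda^n$ be the last term of its lower central series. Both are stable under the star and under $\mathfrak g_{\bar0}$.

We have $\omega|_{\mathfrak z}\ne0$. Otherwise positivity would make $\mathfrak z$ even, and $\hat{\mathfrak z}$ would contradict Lemma 1(b). If $n\ge2$, then $\mathfrak z\subset[\mathfrak r,\mathfrak r]$ and $[\mathfrak r,\mathfrak z]=0$, so the Jacobi identity gives $\omega|_{\mathfrak z}=0$. Hence $n=1$.

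Now $B(x,y)=(-1)^{|x|}\omega(x\xi,y\xi)$ is an invariant form on $\mathfrak s=\mathfrak a/\mathfrak r$. By Schur's lemma, $(x\xi)^*$ is a fixed multiple of $x^*\xi$ for even $x$. So $B(x,x^*)$ is, up to a constant, positive definite on $\mathfrak s_{\bar0}$.

For Hermitian odd $Q\in\mathfrak s$, the Hermitian element $x=[Q,Q]$ satisfies
$$B(x,x)=B(Q,[Q,[Q,Q]])=0.$$
Thus $[\mathfrak s_{\bar1},\mathfrak s_{\bar1}]=0$, which forces $\mathfrak s_{\bar1}=0$. So $\mathfrak s$ is a Lie algebra, and its real form is compact.

*The case $n=0$.* Now $\mathfrak a$ is simple with nonzero odd part. Apply Lemma 1(a) to $\mathfrak a$ itself. A Cartan subalgebra of $\mathfrak a_{\bar0}$ acts diagonalizably on $\mathfrak a$, and the star exchanges the root spaces of $\alpha$ and $-\alpha$. This excludes the following entries in Kac's classification [K].

- In the periplectic algebras, $2\varepsilon_1$ is a root and $-2\varepsilon_1$ is not.
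- In $W(m)$ with $m\ge3$, and in $S(m),\tilde S(m)$ with $m\ge4$, the root $-\varepsilon_1$ has multiplicity one and $\varepsilon_1$ has multiplicity at least two.
- In $H(m)$ with $m\ge5$, the Cartan subalgebra contains the nilpotent element with Hamiltonian $\xi_1\eta_1\xi_2\eta_2$.

So $\mathfrak a$ is basic or is $\mathfrak{psq}(m)$ with $m\ge3$. This proves Theorem A(5).

### 4.3. Their representations

Since $\mathfrak a$ is perfect, a derivation of $\mathfrak a$ has at most one lift to $\hat{\mathfrak a}$ that kills $1$. By Step 2, $N$ is determined by its restriction to $\mathfrak a$, and the centralizer of $\mathfrak a$ acts by scalars. So we may replace $\mathfrak g$ by its image in $\operatorname{Der}\mathfrak a$. This image is generated by odd derivations.

Let $\mathfrak a=\mathfrak k\otimes\Lambda(\xi)$, normalized so that $(x\xi)^*=x^*\xi$. Its odd derivations are $\mathfrak k\xi\oplus\mathbb C\partial_\xi$, so minimality gives $\mathfrak g=\mathfrak a\rtimes\mathbb C\partial_\xi$.

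Normalize $\pi$ to be an ordinary representation on $\mathfrak k$. For a Hermitian orthonormal basis $e_j$ of $\mathfrak k$, the operators $\psi_j=\pi(e_j\xi)$ satisfy $[\psi_j,\psi_k]=\kappa\delta_{jk}$ with $\kappa>0$. Let $s_j$ be the spin action of $e_j$ in this Clifford algebra. The operators $v_j=\pi(e_j)-s_j$ commute with the $\psi_k$ and represent $\mathfrak k$.

Hence $N=S\otimes V$, where $S$ is the simple Clifford module and $V$ is a simple unitary $\mathfrak k$-module. By Lemma 1(c), $V$ has an extremal weight, so it is finite-dimensional. Conversely, for any $(\kappa,V)$, Kostant's cubic Dirac operator [Ko]
$$\pi(\partial_\xi)=\kappa^{-1}\sum_j\psi_j\left(v_j+\tfrac13s_j\right)$$
is Hermitian, commutes with $\mathfrak k$, and satisfies $[\pi(\partial_\xi),\psi_j]=\pi(e_j)$. Its square commutes with $\hat{\mathfrak a}$, so it is a scalar. This is the *Dirac representation*, and Theorem A(2) follows.

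Odd derivations of basic superalgebras are inner, and $\operatorname{Der}\mathfrak{psq}(n)=\mathfrak{pq}(n)$ [K, §5.1]. So $X(\mathfrak g,\mathfrak a)=\operatorname{Irr}(\mathfrak a)$ for simple $\mathfrak a$, except when $\mathfrak g=\mathfrak{pq}(n)$. That case is treated in §7.

## 5. A local-to-global principle

In this section $\mathfrak g$ is basic, or $\mathfrak{gl}(n|n)$, or a Levi subalgebra of one of these. It has a $*$-stable Cartan subalgebra $\mathfrak t$ with real roots, and a system $\Pi$ of simple roots. Call an even root *compact* if $\alpha([x_\alpha,x_\alpha^*])>0$.

Let $\Pi_0\subset\Pi$ consist of compact even roots, and let $\mathfrak m\supset\mathfrak t$ be its Levi subalgebra. Assume that every positive root $\alpha$ outside $\mathfrak m$ has a root vector with
$$[x_\alpha,x_\alpha^*]=h_\alpha.\tag{1}$$
For $\beta\in\Pi\setminus\Pi_0$, let $\mathfrak l_\beta$ be the Levi subalgebra of $\Pi_0\cup\{\beta\}$.

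Let $L$ be a simple highest weight module whose highest weight $\lambda$ is real and $\mathfrak m$-dominant integral. It has a nondegenerate contravariant Hermitian form, which we take positive on the highest weight vector.

By (1), the Casimir element is $2\sum x_\alpha^*x_\alpha$ plus a central element of $U(\mathfrak m)$. So for $v$ in the $\mathfrak m$-isotypic component of highest weight $\mu$,
$$c(\mu)\langle v,v\rangle=2\sum_\alpha\langle x_\alpha v,x_\alpha v\rangle,\qquad c(\mu)=(\lambda+2\rho,\lambda)-(\mu+2\rho,\mu).\tag{2}$$
The sum is over the positive roots outside $\mathfrak m$. This identity underlies the Dirac inequality method of Parthasarathy and [EHW, GZ, Sch]. We use it without estimating $c(\mu)$.

**Lemma 4.** *Suppose that, for every $\beta\in\Pi\setminus\Pi_0$, all simple highest weight subquotients of $L|_{\mathfrak l_\beta}$ are unitary. Then $L$ is unitary.*

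*Proof.* Grade $L=\bigoplus_{d\ge0}L_d$ by the number of simple roots outside $\Pi_0$ subtracted from $\lambda$. Each $L_d$ is a finite-dimensional $\mathfrak m$-module, and $L_0$ is positive definite.

Assume that $L_{<d}$ is positive definite, and let $Y$ be an $\mathfrak m$-isotypic component of $L_d$. For $0\ne v\in Y$, the right side of (2) is positive, because $L$ is simple. So the form is definite on $Y$. It suffices to find one nonzero vector of nonnegative norm in $Y$.

Take an $\mathfrak m$-highest vector $v\in Y$. There is $\beta\in\Pi\setminus\Pi_0$ with $x_\beta v\ne0$. Put $N=U(\mathfrak l_\beta)L_{<d}$. We claim that the form is positive semidefinite on $N$.

Each weight space of $L_{<d}$ is the orthogonal sum of its $\mathfrak l_\beta$-singular vectors and the images of higher weight spaces under lowering operators of $\mathfrak l_\beta$. Hence $N=\sum U(\mathfrak l_\beta)w_j$, for mutually orthogonal singular weight vectors $w_j$ of positive norm. These highest weight modules are mutually orthogonal. On each of them the form is pulled back from its simple quotient, which is unitary by hypothesis. This proves the claim.

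The vector $u=x_\beta^*x_\beta v$ lies in $N$, and $\langle u,v\rangle=\langle x_\beta v,x_\beta v\rangle>0$. So the $Y$-component of $u$ is nonzero. It lies in $N$, since $N$ is $\mathfrak m$-stable. Thus $Y$ is positive definite. ∎

## 6. Proof of Theorem B

### 6.1. Part (a)

Let $\mathfrak a$ be basic and let $M\in\operatorname{Irr}(\mathfrak a)$ be nontrivial.

*Central extensions.* By [IK], $\mathfrak a$ has no nontrivial central extension unless $\mathfrak a=\mathfrak{psl}(n|n)$. For $n\ge3$ the universal one is $\mathfrak{sl}(n|n)$. The star lifts to it and exchanges its two odd components, because it negates roots.

For $n=2$, write $\mathfrak a_{\bar1}=\mathbb C^2\otimes\mathbb C^2\otimes U$ with $\dim U=2$. The bracket is given by a symplectic form $A$ on $U$. The cocycle, normalized to vanish on $\mathfrak a_{\bar0}$, is given by a symmetric form $S$.

Identify two opposite odd root spaces with $U$, and write the star between them as $u\mapsto\bar u$. For a fixed Hermitian $h$, after rescaling the forms,
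$$[\pi u,(\pi u')^*]=A(u,\bar u')\,\pi(h)+S(u,\bar u').$$
Applying the functional $f$ of Lemma 1 gives a positive definite form. So the two Hermitian forms on the right have a common orthogonal basis $u_1,u_2$. Then $\bar u_1\in\mathbb Cu_2$, $\bar u_2\in\mathbb Cu_1$ and $S(u_i,u_i)=0$.

This basis defines a $\mathbb Z$-grading whose odd parts are exchanged by the star, and for which the cocycle is a multiple of that of $\mathfrak{sl}(2|2)$. If $S\neq0$, it determines the two lines.

So for all $n$, $M$ is an $\mathfrak{sl}(n|n)$-module, and the star extends to $\mathfrak{gl}(n|n)$ with Hermitian grading element. Let $\mathfrak g=\mathfrak{gl}(n|n)$ in this case, and $\mathfrak g=\mathfrak a$ otherwise.

*The grading.* Use the Cartan subalgebra given by Lemma 1. Choose the invariant form so that $H(x,y)=(x,y^*)$ is Hermitian. Let $P$ be the set of odd roots on whose root space $H$ is positive. The odd roots are $P\sqcup-P$, since the invariant form is skew on the odd part.

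For $\alpha\in P$, normalize $[x_\alpha,x_\alpha^*]=h_\alpha$. This acts on $M$ as a nonzero nonnegative operator. So the weights of $M$ satisfy (BPS). Also no nontrivial nonnegative combination of $P$ vanishes, so some linear functional is positive on $P$.

Let $\mathfrak g_{\pm1}$ be the sum of the root spaces of $\pm P$. Let $\mathfrak k$ be spanned by the Cartan subalgebra and the compact root spaces, and $\mathfrak p$ by the other even root spaces. The sign of $H$ is constant along strings of a compact root and alternates along strings of a noncompact root. Together with invariance of the form, this gives
$$[\mathfrak k,\mathfrak g_{\pm1}]\subset\mathfrak g_{\pm1},\quad[\mathfrak p,\mathfrak g_{\pm1}]\subset\mathfrak g_{\mp1},\quad[\mathfrak g_1,\mathfrak g_{-1}]\subset\mathfrak k,\quad\mathfrak g_{\pm2}:=[\mathfrak g_{\pm1},\mathfrak g_{\pm1}]\subset\mathfrak p.$$
The positive functional forces $[\mathfrak g_2,\mathfrak g_1]=0$ and $\mathfrak p=\mathfrak g_2\oplus\mathfrak g_{-2}$. So we have a $\mathbb Z$-grading with $\mathfrak g_0=\mathfrak k$.

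This grading is defined by a Cartan element on which every odd root equals $\pm1$. Such elements are easily listed.

- In type A, one of the two families of coordinates is constant, and the other differs from it by $\pm1$.
- For $\mathfrak{osp}$, one family vanishes and the other equals $\pm1$.
- For $D(2,1;\alpha)$ and $F(4)$, exactly one coordinate is nonzero.
- For $G(3)$, the $G_2$-component vanishes.

In each case $\mathfrak g_2$ lies in one simple ideal of $\mathfrak g_{\bar0}$. Changing the sign of the form, and with it that of $P$, we may assume that all roots of $\mathfrak g_2$ have $(\gamma,\gamma)<0$. This is the list of §1. Conversely, each entry is realized by prescribing the signs of the star on Chevalley generators.

*Highest weights.* A lowest energy vector is extremal for $\mathfrak k$. By unitarity it generates a finite-dimensional $\mathfrak k$-module, so $M$ is $\mathfrak k$-finite.

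A root $\gamma$ of $\mathfrak g_2$ is a sum of two elements of $P$, so $(\mu,\gamma)\ge0$ for all weights $\mu$. Since $(\gamma,\gamma)<0$, the operator $x_\gamma$ is locally nilpotent. Hence $M^{\mathfrak g_2}\ne0$, and on this space $\mathfrak g_1$ acts through an exterior algebra. So $M$ has a $\mathfrak k$-highest vector killed by $\mathfrak g_1$.

Thus $M$ is the quotient of a Verma module by the radical of its contravariant form, that is, $M=L(\lambda)$. This proves (a).

### 6.2. Part (b)

Condition (BPS) is necessary, since $h_\alpha=[x_\alpha,x_\alpha^*]$ for $\alpha\in P$.

For the converse, take as positive roots those of $\mathfrak g_1\oplus\mathfrak g_2$ and the positive roots of $\mathfrak k$. Let $\mathfrak m$ be spanned by $\mathfrak t$ and the compact root spaces with $(\gamma,\gamma)<0$. Then (1) holds: for $P$ by definition, and for the remaining even roots because they are either compact with $(\gamma,\gamma)>0$ or noncompact with $(\gamma,\gamma)<0$.

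Let $\alpha$ be an odd simple root. The $\mathfrak m$-module generated by $x_\alpha$ has isotropic weights $\alpha=\alpha_1,\dots,\alpha_n$, whose consecutive differences are simple roots of $\mathfrak m$. These chains are as follows.

- In entries 1–4 there is the chain $\delta_i-\varepsilon_1$. Entry 1 also has $\varepsilon_N-\delta'_l$, and entry 3 also has $\delta_i+\varepsilon_1$.
- In entry 6 with $s_2<0$, the chain is $\delta-\varepsilon_1-\varepsilon_2,\ \delta-\varepsilon_1+\varepsilon_2$.
- In entry 8, it is $\frac12(\delta_0\pm\delta_1\pm\delta_2)-\varepsilon$, with signs in the order $--,\ -+,\ +-,\ ++$.
- In entries 7 and 9, and in entry 6 with $s_2>0$, it consists of the lowest root in $P$.

The form is negative definite on the span of the roots of $\mathfrak m$. So
$$(\alpha_i,\alpha_j)=-\tfrac12(\alpha_i-\alpha_j,\alpha_i-\alpha_j)\ge0.\tag{3}$$
Hence $\alpha_i+\alpha_j$ has nonnegative square and is not a root of $\mathfrak g_2$. The even part of $\mathfrak l_\alpha$ is therefore $\mathfrak m$, and its odd roots are the $\pm\alpha_i$.

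Assume (BPS). We verify the hypothesis of Lemma 4. For an even simple root $\beta$ we have $\mathfrak l_\beta\subset\mathfrak k$, and there is nothing to prove.

For an odd simple root $\alpha$, let $L'$ be a simple highest weight subquotient of $L(\lambda)|_{\mathfrak l_\alpha}$. It is finite-dimensional. So it is also a highest weight module for the positive system
$$\Delta^+(\mathfrak m)\cup\{-\alpha_1,\dots,-\alpha_n\}.$$
Now *negate the invariant form* on $\mathfrak l_\alpha$. Then (1) holds for every root of this positive system, so Lemma 4 applies to $L'$ with $\Pi_0=\emptyset$.

The Levi subalgebras to be checked are of two kinds. The first is $\mathfrak t$ plus a compact $\mathfrak{sl}_2$, whose finite-dimensional modules are unitary. The second is $\mathfrak t+\mathbb Cx+\mathbb Cx^*$, with $x^2=0$ and $[x,x^*]=h_{\alpha_n}$. Its highest weight modules are spanned by $v$ and $x^*v$, and
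$$\langle x^*v,x^*v\rangle=(\mu,\alpha_n)\langle v,v\rangle\ge0$$
by (BPS), where $\mu$ is the weight of $v$ and the pairing is the original one.

Thus $L'$ is unitary. Lemma 4 for $\mathfrak g$ now shows that $L(\lambda)$ is unitary. ∎

### 6.3. Part (c), outside entry 5

For each chain, put $\lambda^{(0)}=\lambda$ and define
$$u_i=(\lambda^{(i-1)},\alpha_i),\qquad\lambda^{(i)}=\begin{cases}\lambda^{(i-1)}-\alpha_i,&u_i\ne0,\\ \lambda^{(i-1)},&u_i=0.\end{cases}$$
These are the highest weights of $L(\lambda)$ after successive odd reflections in $\alpha_1,\dots,\alpha_n$ [Mu]. Odd reflections were used to constrain unitarity in type A in [GV].

**Claim.** *(BPS) holds if and only if all $u_i\ge0$, for every chain.*

Necessity is clear. For sufficiency, note that $\lambda^{(n)}$ is the highest weight for the positive system $\Delta'$ obtained by negating the $\alpha_i$. We show that $(\alpha_n,\gamma)\le0$ for all $\gamma\in\Delta'$.

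For $\gamma=-\alpha_i$ this is (3). For $\gamma\in\Delta^+(\mathfrak m)$ it holds because $\alpha_n$ is $\mathfrak m$-dominant and $(\gamma,\gamma)<0$.

The remaining roots are the positive roots outside $\mathfrak l_\alpha$. They are permuted by the Weyl group of $\mathfrak m$, so we may replace $\alpha_n$ by $\alpha$. Suppose $(\alpha,\gamma)>0$.

- If $\gamma$ is compact, then $(\gamma,\gamma)>0$, so $\alpha-\gamma$ is a root in $P$. This contradicts simplicity of $\alpha$.
- If $\gamma$ or $2\gamma$ is a root of $\mathfrak g_2$, adding that root to $\alpha$ gives a root of degree three, which is impossible.
- If $\gamma$ is isotropic, one of $\gamma\pm\alpha$ is a root, because $h_\alpha$ does not kill $x_\gamma$. The sum has positive square, so it is not a root of $\mathfrak g_2$. The difference has degree zero and negative square, so it is a root of $\mathfrak m$. Then $\gamma$ is a root of $\mathfrak l_\alpha$, a contradiction.

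Hence every weight $\mu$ satisfies $(\mu,\alpha_n)\ge(\lambda^{(n)},\alpha_n)=u_n\ge0$. The set of weights is invariant under the Weyl group of $\mathfrak k$, and every root in $P$ is a convex combination of conjugates of an odd simple root. This proves the claim.

We now solve the recursion.

*Entries 1–4.* Here $(\alpha_i,\alpha_j)=1$ for $i\ne j$. Put $x_i=(\lambda,\alpha_i)$. Until a zero occurs, $u_i=x_i-(i-1)$, and this sequence is strictly decreasing. All terms are positive exactly when $x_n>n-1$.

Otherwise the first nonpositive term must vanish, say $x_{k+1}=k$. The later terms are then $x_j-k\le0$, so they must vanish too. This says exactly that $x\in\mathcal W$.

*Entry 6 with $s_2<0$.* The same computation applies, with $x=\bigl(y+|s_2|b_2,\ y-|s_2|b_2\bigr)/(2|s_2|)$.

*Chains of length one.* The condition is $(\lambda,\alpha)\ge0$. This gives entries 7 and 9, and entry 6 with $s_2>0$.

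*Entry 8.* We have $2(\alpha_i,\alpha_j)=2$ for $\{i,j\}=\{1,4\}$ or $\{2,3\}$, and $2(\alpha_i,\alpha_j)=1$ for the other pairs. Until a zero occurs, the numbers $2u_i$ are
$$y+h_1+h_2,\qquad y+h_1-h_2-1,\qquad y-h_1+h_2-3,\qquad y-h_1-h_2-4.$$
Either the last is nonnegative, or the first zero occurs earlier.

- If it is the third, then $2u_4=-2h_2$. So $h_2=0$ and $y=h_1+3$.
- If it is the second, then $2u_3=-2(h_1-h_2)$ must vanish, and $2u_4=-1-2h_1<0$. This case is excluded.
- If it is the first, the next values $-2h_2$ and $-2h_1$ must vanish. So $h_1=h_2=y=0$.

### 6.4. Part (c), entry 5

Put $r=r(a)$. Suppose the condition holds. Then $(a,b_1)$ with $b_1=a_n-r$ satisfies entry 3. The highest weight vector of that unitary $\mathfrak{osp}(2|2n)$-module generates a unitary $\mathfrak{osp}(1|2n)$-module of highest weight $\lambda$.

Conversely, suppose $L(\lambda)$ is unitary. Use (2) with $\mathfrak m=\mathfrak k=\mathfrak{gl}_n$ and $\rho=\sum(i-\frac12)\delta_i$. For $r\le j\le n$, put $\mu_j=\lambda-\delta_{r+1}-\dots-\delta_j$. Then
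$$c(\mu_j)=\sum_{i=r+1}^j(2a_n-2i+2)=(j-r)(2a_n-r-j+1).$$

As a $\mathfrak k$-module, the generalized Verma module is $F_r\otimes\Lambda(\mathbb C^n)\otimes S(S^2\mathbb C^n)$, where $F_r$ has highest weight $\lambda$. The weight $\mu_j$ adds a single column of boxes to $a$. By the Littlewood–Richardson rule, its $\mathfrak k$-type $F_j$ occurs once. Only the last added box can be removed while staying among the $\mathfrak k$-types of this module, so $\mathfrak g_1F_j\subset F_{j-1}$.

If $c(\mu_j)\ne0$, then $F_j$ is not singular, and so $\mathfrak g_1F_j=F_{j-1}$. Thus the $F_j$ survive in $L(\lambda)$ as long as no $c(\mu_j)$ with $j>r$ has vanished.

By (2), a surviving $F_j$ with $j>r$ has $c(\mu_j)>0$. Hence either all these numbers are positive, or the first nonpositive one is zero. That is,
$$2a_n-r\in\{r,\dots,n-1\}\cup(n-1,\infty).$$
This completes the proof of Theorem B. ∎

## 7. Proof of Theorems C and A(4)

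Write the odd elements of $\mathfrak q(n)$ as $\xi_x$, with $x\in\mathfrak{gl}_n$ and $[\xi_x,\xi_y]=xy+yx$. A cocycle on $\mathfrak{psq}(n)$, normalized on the even part, is an invariant symmetric form on the odd copy of $\mathfrak{sl}_n$. So projective modules are $\mathfrak{sq}(n)$-modules.

*The star.* Suppose there is a faithful unitary module. By Lemma 1(a), we may take $x^*=\eta x^\dagger\eta$ with $\eta$ diagonal and $\eta_i=\pm1$. Schur's lemma and the bracket give $\xi_x^*=\pm\xi_{x^*}$. The automorphism $x\mapsto-x^t$, $\xi_x\mapsto i\xi_{x^t}$ changes this sign, so we normalize it to be $+$.

If $\eta_i\ne\eta_j$, then
$$[\xi_{e_{ij}},\xi_{e_{ij}}^*]+(\xi_{e_{ii}-e_{jj}})^2=0,$$
which contradicts positivity. So the even real form is $\mathfrak{su}_n$. By Lemma 1(c), all elements of $\operatorname{Irr}(\mathfrak{psq}(n))$ and $\operatorname{Irr}(\mathfrak{pq}(n))$ are then finite-dimensional.

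*Necessity.* Let $\mathcal H=\{x\in\mathbb R^n:\sum x_i=0\}$, viewed as diagonal matrices. On the highest weight space,
$$\xi_x^2=q_\lambda(x):=\sum\lambda_ix_i^2\qquad(x\in\mathcal H).$$
So $q_\lambda$ is positive semidefinite on $\mathcal H$.

This is automatic if $\lambda_n\ge0$. If $\lambda_n<0$, it forces $\lambda_{n-1}>0$. By Cauchy–Schwarz it is then equivalent to $\lambda_n+(\sum_{i<n}\lambda_i^{-1})^{-1}\ge0$, that is, to $\sum_i\lambda_i^{-1}\le0$.

If $\lambda_i=\lambda_{i+1}$, the highest weight space is killed by $e_{i+1,i}$ and by $\xi_{e_{i,i+1}}$. It is therefore killed by $\xi_{e_{ii}-e_{i+1,i+1}}$, so $\lambda_i+\lambda_{i+1}=0$.

*Sufficiency.* The natural $\mathfrak q(n)$-module is unitary. By Sergeev [Se], its tensor powers contain the simple module of every strict partition with at most $n$ parts. This settles the case $\lambda_n=0$.

Otherwise $\lambda=\nu+\tau$, where $\nu$ is a strict partition with exactly $n-1$ nonzero parts. The form $q_{\nu+\tau}$ on $\mathcal H$ is semidefinite exactly on a half-line $\tau\ge\tau_0$, with $\tau_0<0$. It is definite for $\tau>\tau_0$.

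Write $q_{\nu+\tau}(x)=|A_\tau x|^2$, with $A_\tau\ge0$ continuous in $\tau$. Fix a unitary Clifford module $(T,\gamma)$ of $\mathcal H$. Let $\xi_x$ act on $T$ by $\gamma(A_\tau x)$, and the even Cartan subalgebra by $\nu+\tau$. The induced modules $U(\mathfrak n^-)\otimes T$ carry contravariant forms that are continuous in $\tau$.

We claim that on each weight space the rank of this form is constant for $\tau>\tau_0$. Penkov's theorem [P] says that if $\lambda_i-\lambda_{i+1}\in\mathbb Z_{>0}$ and $\lambda_i+\lambda_j\ne0$ for $i\ne j$, then the simple $\mathfrak q(n)$-module $L$ of highest weight $\lambda$ satisfies
$$\frac{e^{-\lambda}\operatorname{ch}L}{\dim L_\lambda}=\prod_{\alpha>0}\frac{1+e^{-\alpha}}{1-e^{-\alpha}}\sum_{w\in S_n}\operatorname{sgn}(w)\,e^{w\lambda-\lambda}.$$
For $\tau>\tau_0$ the hypothesis holds, since $\lambda_i+\lambda_j=q_\lambda(e_i-e_j)>0$. The right side does not depend on $\tau$.

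The same formula holds for $\mathfrak{sq}(n)$. Indeed, the two algebras have the same $\mathfrak n^\pm$, and for both one divides the induced module by the vectors $v$ such that $U(\mathfrak n^+)v$ has zero top component. Moreover $L_\lambda$ is semisimple over the Cartan subalgebra of $\mathfrak{sq}(n)$, since $q_\lambda|_{\mathcal H}$ is nondegenerate. So $L$ restricts to a direct sum of simple $\mathfrak{sq}(n)$-modules of highest weight $\lambda$. This proves the claim.

The signature is therefore constant for $\tau>\tau_0$. The form is positive semidefinite at $\tau=0$, hence for all $\tau>\tau_0$, and at $\tau_0$ by continuity. This proves Theorem C.

*Extension to $\mathfrak{pq}(n)$.* By Step 2 of Proposition 3, a module extends exactly when some odd operator induces the derivation $\operatorname{ad}\xi_I$. Such an operator can be replaced by its Hermitian part.

If $\lambda_n=0$ or $\tau>\tau_0$, we have seen that the module is a direct summand of the restriction of a $\mathfrak q(n)$-module. Compressing $\xi_I$ gives the required operator.

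If $\tau=\tau_0$, then $x=(\lambda_i^{-1})_i$ lies in $\mathcal H$ and $q_\lambda(x)=0$. So $\xi_x$ kills the highest weight space. An operator representing $\xi_I$ would preserve that space, while $[\xi_I,\xi_x]=2x$ acts on it by $2n\ne0$. So there is no extension.

This proves Theorem A(4), and completes the proof of Theorem A. ∎

## References

- [AN] S. Azam, K.-H. Neeb, *Finite dimensional compact and unitary Lie superalgebras*, arXiv:1407.4209.
- [CCTV] C. Carmeli, G. Cassinelli, A. Toigo, V. S. Varadarajan, *Unitary representations of super Lie groups and applications to the classification and multiplet structure of super particles*, Comm. Math. Phys. 263 (2006).
- [Ch] S.-J. Cheng, *Differentiably simple Lie superalgebras and representations of semisimple Lie superalgebras*, J. Algebra 173 (1995).
- [DP] V. Dobrev, V. Petkova, *All positive energy unitary irreducible representations of extended conformal supersymmetry*, Phys. Lett. B 162 (1985).
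- [DZS] V. Dobrev, R. B. Zhang, arXiv:hep-th/0402039; V. Dobrev, I. Salom, arXiv:1506.02272 and arXiv:1607.03008.
- [EHW] T. Enright, R. Howe, N. Wallach, *A classification of unitary highest weight modules*, Progr. Math. 40 (1983).
- [FG] R. Fioresi, F. Gavarini, *Real forms of complex Lie superalgebras and supergroups*, Comm. Math. Phys. 397 (2023).
- [FN] H. Furutsu, K. Nishiyama, *Classification of irreducible super-unitary representations of su(p,q|n)*, Comm. Math. Phys. 141 (1991); and arXiv:2206.02378.
- [GPRZ] M. Gould, A. Pulemotov, J. Rasmussen, Y. Zhang, *Classification of irreducible unitary modules over u(p,q|n)*, arXiv:2603.28094.
- [GV] M. Günaydin, D. Volin, *The complete unitary dual of non-compact Lie superalgebra su(p,q|m) via the generalised oscillator formalism, and non-compact Young diagrams*, arXiv:1712.01811.
- [GZ] M. Gould, R. B. Zhang, *Classification of all star irreps of gl(m|n)*, J. Math. Phys. 31 (1990).
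- [IK] K. Iohara, Y. Koga, *Central extensions of Lie superalgebras*, Comment. Math. Helv. 76 (2001).
- [J] H. P. Jakobsen, *The full set of unitarizable highest weight modules of basic classical Lie superalgebras*, Mem. Amer. Math. Soc. 532 (1994).
- [K] V. Kac, *Lie superalgebras*, Adv. Math. 26 (1977).
- [Ko] B. Kostant, *A cubic Dirac operator and the emergence of Euler number multiplets of representations for equal rank subgroups*, Duke Math. J. 100 (1999).
- [Mi] S. Minwalla, *Restrictions imposed by superconformal invariance on quantum field theories*, Adv. Theor. Math. Phys. 2 (1998).
- [Mu] I. Musson, *Lie Superalgebras and Enveloping Algebras*, AMS, 2012.
- [Ne] K.-H. Neeb, *Holomorphy and Convexity in Lie Theory*, de Gruyter, 2000.
- [Nel] E. Nelson, *Analytic vectors*, Ann. of Math. 70 (1959).
- [NS] K.-H. Neeb, H. Salmasian, *Lie supergroups, unitary representations, and invariant cones*, Lecture Notes in Math. 2027 (2011); arXiv:1012.2809.
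- [NY] K.-H. Neeb, M. Yousofzadeh, *Current superalgebras and unitary representations*, arXiv:1707.00282.
- [OY] Y. Oshima, M. Yamazaki, *Determinant formula for parabolic Verma modules of Lie superalgebras*, J. Algebra 495 (2018).
- [P] I. Penkov, *Characters of typical irreducible finite-dimensional q(n)-modules*, Funct. Anal. Appl. 20 (1986).
- [Sa] H. Salmasian, *Unitary representations of nilpotent super Lie groups*, Comm. Math. Phys. 297 (2010).
- [Sch] S. Schmidt, *On the full set of unitarizable supermodules over sl(m|n)*, arXiv:2603.21929.
- [Se] A. Sergeev, *The tensor algebra of the identity representation as a module over the Lie superalgebras Gl(n,m) and Q(n)*, Math. USSR Sb. 51 (1985).
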